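# Homoclinic points of C^∞-generic Hamiltonian diffeomorphisms in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a C^∞ connecting lemma for Hamiltonian diffeomorphisms of arbitrary closed symplectic manifolds. It implies that, C^∞-generically, every hyperbolic periodic point which is not a fixed point has a transverse homoclinic point. On ℂPⁿ, on complex Grassmannians and on many other manifolds, fixed points are included too. This settles Poincaré's problem on the generic existence of homoclinic points for Hamiltonian diffeomorphisms of these manifolds. We also show that positive topological entropy holds on a C^∞-open dense set whenever the generic Conley conjecture holds. The proof develops the continuation argument that Çineli and Seyfaddini used for the strong closing lemma.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge2$. Give $\mathrm{Ham}=\mathrm{Ham}(M,\omega)$ the $C^\infty$ topology. It is a Baire space, by [On]. Define $N\geq 0$ by $c_1(\pi_2(M))=N\mathbb Z$.

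A problem going back to Poincaré asks whether every hyperbolic periodic point of a generic conservative system has a transverse homoclinic point; see [X2, Zh]. Such a point produces a horseshoe, and hence positive topological entropy.

### Previous results

- In the $C^1$ topology the answer is yes, by Takens [Ta] and Xia [X1].
- In dimension two the answer is yes in every $C^r$ topology. This is due to Robinson and Pixton for the sphere [Ro, Pi], Oliveira for the torus [Ol], Xia for Hamiltonian maps [X2], and Le Calvez–Sambarino for all closed orientable surfaces [LS]. The proofs use surface topology.
- In higher dimensions and higher regularity there are results for special systems. These include certain partially hyperbolic maps with two-dimensional centre [Zh], and Hamiltonians satisfying global variational hypotheses [Be, Li].
- On many manifolds, a $C^\infty$-generic Hamiltonian diffeomorphism has infinitely many periodic points [GG1, Su, BSWX], and even infinitely many hyperbolic ones [CGG]. These results do not produce homoclinic points.

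To my knowledge, there was no closed symplectic manifold of dimension at least four on which homoclinic points, or positive entropy, were known to be $C^\infty$-generic in $\mathrm{Ham}$.

### New results

A loop $g_t$ in $\mathrm{Ham}$ based at the identity has a Maslov index $I(g)\in\mathbb Z/N$. Composing a Hamiltonian isotopy with $g_t$ takes contractible orbits to contractible orbits, and shifts their Conley–Zehnder indices by $2I(g)$ modulo $2N$. For a circle action, $\pm I(g)$ is the sum of the weights at any fixed point. See [Se] for these facts. Consider the condition

**(L)** Some loop in $\mathrm{Ham}$ has $I(g)\ne0$.

It holds for every toric manifold with $N\ge2$, because the circle fixing a toric divisor has weight sum $\pm1$ there. This covers $\mathbb{CP}^n$ and products of spheres of arbitrary areas. It also holds for the Grassmannian of $r$-planes in $\mathbb C^d$, $0<r<d$: there $N=d$, and rotating one coordinate gives weight sum $r$. All these manifolds are simply connected.

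Let $H:\mathbb R/\mathbb Z\times M\to\mathbb R$ be smooth, with flow $\varphi_H^t$ and time-one map $\varphi_H$. Let $O$ be a hyperbolic periodic orbit of $\varphi_H$ of minimal period $m$. Its suspension is the embedded circle
$$\hat O=\{(t,\varphi_H^t(x)):x\in O,\ t\in\mathbb R\}\subset \mathbb R/\mathbb Z\times M .$$

Call a smooth function $G\ge0$ on $\mathbb R/\mathbb Z\times M$ *admissible* if $G^{-1}(0)=\hat O$ and the first and second derivatives of $G$ vanish on $\hat O$. Such functions exist, and can be taken constant outside any given neighbourhood of $\hat O$. For every $s$, the set $O$ is a hyperbolic periodic orbit of $\varphi_s:=\varphi_{H+sG}$, with linearization independent of $s$.

**Theorem 1 (connecting lemma).** *Assume one of the following.*

- *(a) $m\ge2$.*
- *(b) $O=\{x\}$, and either $D\varphi_H(x)$ reverses the orientation of the unstable space, or the loop $\varphi^t_H(x)$ is nonzero in $H_1(M;\mathbb Z)$.*
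- *(c) $O=\{x\}$, the loop is contractible, and its Conley–Zehnder index is nonzero modulo $2N$.*
- *(d) $O=\{x\}$, the loop is contractible, and $M$ satisfies (L).*

*Then for every admissible $G$ and Lebesgue-almost every $s\in[0,1]$, the map $\varphi_s$ has a point in $(W^s(O)\cap W^u(O))\setminus O$.*

Embedding a large ball in a rescaled $\mathbb{CP}^n$ gives the same conclusion for every hyperbolic periodic orbit of a compactly supported Hamiltonian on $\mathbb R^{2n}$, with $G$ constant outside a compact set.

**Theorem 2 (generic homoclinic points).** *On every closed symplectic manifold there is a residual set of $\varphi\in\mathrm{Ham}$ for which every hyperbolic periodic point that is not a fixed point has a transverse homoclinic point. If $M$ is simply connected and satisfies (L), this holds for all hyperbolic periodic points.*

A generic $\varphi$ has finitely many fixed points. So on any $M$, at most finitely many hyperbolic points are left out.

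**Theorem 3 (generic positive entropy).** *Let $\mathcal H\subset\mathrm{Ham}$ be the open set of maps having a transverse homoclinic point. Then $\mathcal H$ is dense if and only if the maps with infinitely many periodic points are dense. In particular, a $C^\infty$-open dense set of Hamiltonian diffeomorphisms has positive topological entropy in each of these cases:*

- *$n$ is odd;*
- *$H_{\rm odd}(M;\mathbb Q)\ne0$;*
- *$N\ne1$;*
- *$M$ is not geometrically uniruled.*

I do not treat fixed points outside cases (b)–(d). Nor do I prove Poincaré's stronger conjecture that homoclinic points are dense in the invariant manifolds.

### The idea and its sources

Çineli and Seyfaddini [CS, §5] consider a nonnegative perturbation that creates no periodic orbit. They show that its continuation map is triangular, with the constant cylinders on the diagonal, and they exploit this for all iterates.

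A perturbation that creates no *homoclinic* orbit may create many periodic orbits. However, for high iterates the actions of all orbits other than $O$ move very fast with $s$. We cut the continuation map into many short steps and estimate minors. This shows that, up to a prescribed energy, only the constant cylinders over $O$ contribute to its rank. That is incompatible with the bounded Hofer distance between the $k$-th and $(k+1)$-st iterates.

Several other ideas have precedents. Almost-everywhere existence through monotonicity is due to Struwe [St]; see [Be] for homoclinic orbits in families. Homoclinic orbits arise as limits of long periodic orbits in [Ra]. Floer theory of high iterates near a hyperbolic point appears in [GG2], and the comparison of nearby iterates in [Gü].

## 2. The cost of an excursion

Fix $H$, $O$ and an admissible $G$. For $s\in[0,1]$ put
$$q_s(z)=\int_0^1G\big(t,\varphi^t_{H+sG}(z)\big)\,dt,\qquad 
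\ell(s)=\inf_{z\notin O}\ \sum_{j\in\mathbb Z}q_s(\varphi_s^jz)\in[0,\infty].$$
The function $q_s(z)$ is continuous in $(s,z)$ and nonnegative. It vanishes exactly when $z\in O$.

**Lemma 4.**

1. *If $\ell(s)<\infty$, then $\varphi_s$ has a point in $(W^s(O)\cap W^u(O))\setminus O$.*
2. *The function $\ell$ is positive and lower semicontinuous.*
3. *Let $f$ be continuous, with $0<f<\ell$ on $[0,1]$. There is $k_0$ such that for all $k\ge k_0$, all $s\in[0,1]$ and all $z\in\mathrm{Fix}(\varphi_s^k)\setminus O$,*
$$\sum_{j=0}^{k-1}q_s(\varphi_s^jz)>f(s).$$

*Proof.* (1) If the sum is finite for some $z\notin O$, its terms tend to zero. Hence $\varphi_s^jz\to O$ as $j\to\pm\infty$.

(2) The orbit $O$ is hyperbolic uniformly in $s\in[0,1]$. So it has a small open neighbourhood $U$ containing no other full orbit of any $\varphi_s$. The infimum defining $\ell$ may therefore be taken over the compact set $M\setminus U$. On $[0,1]\times(M\setminus U)$ the sum is positive and lower semicontinuous. Its minimum over $z$ has the same two properties.

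(3) Otherwise there are counterexamples $(k_i,s_i,z_i)$ with $k_i\to\infty$. Moving $z_i$ along its orbit, we may assume $z_i\notin U$. Pass to a subsequence with $s_i\to s$ and $z_i\to z\notin U$. Whenever $2p+1\le k_i$, periodicity gives
$$\sum_{|j|\le p}q_{s_i}(\varphi_{s_i}^jz_i)\le f(s_i).$$
Letting $i\to\infty$ and then $p\to\infty$ gives $\ell(s)\le f(s)$, a contradiction. ∎

We shall prove Theorem 1 by showing that $\int_0^1\ell(s)\,ds<\infty$.

## 3. The Floer theory used

We need only Floer complexes and monotone continuation maps. On a general closed symplectic manifold these are constructed by Pardon [Pa]; see Varolgunes [Va] for the form over the Novikov ring used here. Sign conventions are those of [CS].

Let
$$\Lambda=\Big\{\sum a_iT^{\lambda_i}: a_i\in\mathbb Q,\ 0\le\lambda_i\to\infty\Big\}.$$
This is a local ring. Its maximal ideal $\mathfrak m$ consists of the series with no constant term. Fix a compatible almost complex structure $J$ and a circle $S=\mathbb R/\tau\mathbb Z$.

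For a nondegenerate Hamiltonian $K:S\times M\to\mathbb R$, the complex $CF(K)$ is the free $\Lambda$-module on the finite set of $\tau$-periodic orbits, contractible or not. The *parity* of an orbit is the sign of $\det(1-D\varphi_K^\tau)$ at its initial point. The *type* of an orbit consists of its free homotopy class, its parity and, if it is contractible, its Conley–Zehnder index modulo $2N$.

The differential preserves the homotopy class, reverses parity and lowers the index by one. So for any quotient ring $R$ of $\Lambda$, the module $HF(K;R)=H(CF(K)\otimes R)$ is graded by types.

Fix a smooth nondecreasing function $\beta$ with $\beta(\sigma)=0$ for $\sigma\le0$ and $\beta(\sigma)=1$ for $\sigma\ge1$. Given nondegenerate $K^+\ge K^-$, put $K^\sigma=(1-\beta(\sigma))K^++\beta(\sigma)K^-$. The continuation map $\Psi:CF(K^+)\to CF(K^-)$ counts solutions of
$$\partial_\sigma u+J\big(\partial_tu-X_{K^\sigma}(u)\big)=0$$
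running from an orbit $y^+$ of $K^+$ to an orbit $y^-$ of $K^-$. Each has weight $T^{e(u)}$, where
$$
\begin{aligned}
e(u)&=\int u^*\omega+\int_SK^+(t,y^+)\,dt-\int_SK^-(t,y^-)\,dt\\
&=\iint|\partial_\sigma u|^2+\iint\beta'(\sigma)\,(K^+-K^-)(t,u).
\end{aligned}\tag{1}
$$

A *configuration* is an element of the compactified moduli space. It consists of one such solution, possibly with Floer cylinders attached at its ends and with sphere bubbles. Its total weight exponent $e$ is $e(u)$ plus the energies of the other components.

We use these standard properties.

- **(F1)** Continuation maps are type-preserving chain maps. For $K\ge K'\ge K''$, the composite of the two continuation maps is chain homotopic over $\Lambda$ to the direct one.
- **(F2)** Let $w\ge0$ depend only on $t$. Replacing $K^\pm$ by $K^\pm\pm w$ leaves the complexes unchanged and multiplies $\Psi$ by $T^{2\int w}$.
- **(F3)** An empty compactified moduli space contributes $0$. One consisting of a single regular unbroken solution contributes $\pm1$. This is the property of virtual counts used in [CS, §5].

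## 4. Continuation along a steep family

In this section we fix the following data.

- Smooth functions $K,F:S\times M\to\mathbb R$ with $F\ge0$. Write $K_s=K+sF$.
- A finite, possibly empty, set $\mathcal X$ of nondegenerate $\tau$-periodic orbits of $K$, all of the same parity. Along them, $F$ vanishes together with its first and second derivatives.
- A continuous function $f:[0,1]\to(0,\infty)$ such that, for all $s\in[0,1]$,
$$\int_SF(t,y(t))\,dt>f(s)\quad\text{for every $\tau$-periodic orbit $y\notin\mathcal X$ of $K_s$.}\tag{2}$$

**Proposition 5.** *Let $0<a<b<1$. Let $E>0$ be smaller than each of the integrals of $f$ over $[0,a]$, $[a,b]$ and $[b,1]$, and put $R=\Lambda/T^E\Lambda$. For every $\varepsilon>0$ there are nondegenerate Hamiltonians $K^+\ge K^-$, with $|K^+-K_b|<\varepsilon$ and $|K^--K_a|<\varepsilon$, such that*
$$\operatorname{im}\big(HF(K^+;R)\to HF(K^-;R)\big)\cong R^{\mathcal X}.$$
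*Here $R^{\mathcal X}$ is the free module on $\mathcal X$, and the isomorphism preserves types.*

Put $c=\min f/\tau$ and $V=\{F>c\}\subset S\times M$. By (2), the graph of every periodic orbit of $K_s$ outside $\mathcal X$ meets $V$. The graphs of the orbits in $\mathcal X$ avoid $\overline V$, and these orbits are nondegenerate for every $K_s$.

The usual transversality argument therefore gives, for each $s$, arbitrarily $C^\infty$-small functions $h$ supported in $V$ such that $K_s+h$ is nondegenerate. The set $\mathcal X$ is part of the basis of each resulting complex.

### One short step

**Lemma 6.** *There is $\eta_0\in(0,1)$ with the following property. Let $0<\eta\le\eta_0$ and $s,s+\eta\in[0,1]$. Let $h,h'$ be supported in $V$, with $C^3$-norms at most $c\eta^2/2$. Suppose that $K^-=K_s+h$ and $K^+=K_{s+\eta}+h'$ are nondegenerate. Then $K^+\ge K^-$, and the continuation map has the form*
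$$\Psi=P+T^{\eta f(s)}Q .$$
*Here $Q$ has entries in $\Lambda$, $Py=\pm y$ for $y\in\mathcal X$, and $Py=0$ for all other generators.*

*Proof.* We have $|h'-h|\le\eta^2F$ everywhere, so
$$K^+-K^-\ge(\eta-\eta^2)F\ge0.\tag{3}$$

For $y\in\mathcal X$, the constant cylinder $u(\sigma,t)=y(t)$ is a solution with $e=0$. The second derivatives of $F$ vanish along $y$, so the linearized operator is independent of $\sigma$. Since $y$ is nondegenerate, this operator is invertible, and the solution is regular.

By (F3), it remains to show that for small $\eta$ these are the only configurations with $e<\eta f(s)$. Suppose not. Then there are other such configurations for some data $(\eta_i,s_i,h_i,h_i')$, with $\eta_i\to0$, $s_i\to s$ and $e_i<\eta_if(s_i)$.

All contributions to $e_i$ are nonnegative, and $e_i\to0$. So for large $i$ there are no sphere bubbles, and the energy of every cylinder tends to zero. The Hamiltonians converge to $K_s$ in $C^3$, uniformly in $\sigma$. Since no bubble can form, elliptic compactness gives:

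> (∗) If $v_i$ is any cylinder of the $i$-th configuration and $\sigma_i\in\mathbb R$, then a subsequence of $v_i(\sigma_i+\cdot,\cdot)$ converges in $C^1_{\rm loc}$ to a constant cylinder over a periodic orbit of $K_s$.

Let $u_i$ be the component solving the continuation equation. By (∗), we may assume that $u_i\to y$ on $[0,1]\times S$, where $y$ is a periodic orbit of $K_s$. By (1) and (3),
$$f(s_i)>\frac{e_i}{\eta_i}\ge(1-\eta_i)\iint\beta'(\sigma)F(t,u_i)\ \longrightarrow\ \int_SF(t,y(t))\,dt .$$
Hence $y\in\mathcal X$, by (2).

Choose $\delta>0$ smaller than the injectivity radius, with two further properties. No other periodic orbit of $K_s$ lies within $C^0$-distance $2\delta$ of $y$. The $\delta$-tube around the graph of $y$ misses $\overline V$.

By (∗), for large $i$ no loop $v_i(\sigma,\cdot)$ of the configuration has distance from $y$ in $[\delta/2,\delta]$. The configuration is a continuous path of loops, and $u_i(0,\cdot)\to y$. So the whole configuration lies in the tube.

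In the tube $h_i=h_i'=0$. Thus all asymptotic orbits are orbits of $K_{s_i}$ or $K_{s_i+\eta_i}$, and they converge to $y$. The orbit $y$ is nondegenerate and is common to the whole family. By the implicit function theorem, all asymptotic orbits equal $y$ for large $i$.

The configuration is therefore homotopic, relative to its ends, to the constant cylinder over $y$. The first line of (1) gives $e_i=0$. Every component then has zero energy, so the configuration is that constant cylinder. This is a contradiction. ∎

The number $\eta_0$ may depend on all the data of this section, including $\tau$. We will need no uniformity.

### Many short steps

**Lemma 7.** *Let $\Psi:C\to C'$ be a composite of maps $\Psi_j=P_j+T^{e_j}Q_j$ as in Lemma 6, with $e_j>0$ and $\sum e_j\ge E$. Give $R^{\mathcal X}$ the zero differential. Then $\Psi\otimes R$ factors into type-preserving chain maps*
$$C\otimes R\xrightarrow{\ \pi\ }R^{\mathcal X}\xrightarrow{\ \iota\ }C'\otimes R .$$
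*Modulo $\mathfrak m$, and up to signs of basis elements, $\pi$ is the coordinate projection and $\iota$ is the coordinate inclusion.*

*Proof.* Let $r=|\mathcal X|$. Every $(r+1)\times(r+1)$ minor of $\Psi_j$ uses a column not indexed by $\mathcal X$, so it is divisible by $T^{e_j}$. Exterior powers respect composition. Hence every such minor of $\Psi$ is divisible by $T^E$. If $r=0$, this says that $\Psi\otimes R=0$, and we are done.

If $r>0$, list the generators in $\mathcal X$ first and write
$$\Psi=\begin{pmatrix}A&B\\ B'&D\end{pmatrix}.$$
Modulo $\mathfrak m$, the block $A$ is diagonal with entries $\pm1$, and the other blocks vanish. So $A$ is invertible over $\Lambda$.

Each entry of $D-B'A^{-1}B$ is an $(r+1)\times(r+1)$ minor of $\Psi$ divided by $\det A$. It therefore vanishes in $R$. Thus over $R$ we have $\Psi=\iota\pi$, where
$$\pi=\begin{pmatrix}A&B\end{pmatrix},\qquad \iota=\begin{pmatrix}1\\ B'A^{-1}\end{pmatrix}.$$
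Both maps preserve types, $\pi$ is surjective, and $\iota$ is injective.

Since $\Psi$ is a chain map, $\partial\iota\pi=\iota\pi\partial$. The image of the right side has the parity of $\mathcal X$, and the image of the left side has the opposite parity. So both sides vanish. Surjectivity of $\pi$ gives $\partial\iota=0$, and injectivity of $\iota$ gives $\pi\partial=0$. ∎

### Proof of Proposition 5

Choose a partition $0=s_0<\dots<s_p=1$ containing $a$ and $b$, of mesh at most $\eta_0$. Take it so fine that the Riemann sum $\sum(s_{j+1}-s_j)f(s_j)$ over each of the three intervals is at least $E$.

Choose nondegenerate Hamiltonians $\tilde K_{s_j}=K_{s_j}+h_j$, with $|h_j|<\varepsilon$, such that Lemma 6 applies to every step. Put $K^+=\tilde K_b$ and $K^-=\tilde K_a$.

Compose the steps within each of the three intervals. Over $R$, Lemma 7 gives
$$CF(\tilde K_1)\xrightarrow{\ \iota_3\pi_3\ }CF(K^+)\xrightarrow{\ \iota_2\pi_2\ }CF(K^-)\xrightarrow{\ \iota_1\pi_1\ }CF(\tilde K_0).$$
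By (F1), the middle arrow induces the continuation map on homology.

The endomorphisms $\pi_2\iota_3$ and $\pi_1\iota_2$ of $R^{\mathcal X}$ are invertible modulo $\mathfrak m$, and hence invertible. So $(\pi_2)_*:HF(K^+;R)\to R^{\mathcal X}$ is surjective, and $(\iota_2)_*:R^{\mathcal X}\to HF(K^-;R)$ is injective. The image of their composite is therefore $R^{\mathcal X}$. ∎

## 5. Proof of Theorem 1

Choose a smooth nondecreasing function $\rho$ with $\rho(t+1)=\rho(t)+1$ and $\rho=0$ near $0$. Replace $H$ by $\rho'(t)H(\rho(t),\cdot)$, and do the same for $G$. Both now vanish near integer times. This changes neither $\varphi_s$, nor $q_s$, nor the types of orbits. The new $G$ still vanishes with its first two derivatives along the trajectories through $O$.

Let $f$ be continuous with $0<f<\ell$. Take a multiple $k$ of $m$ with $k\ge k_0$, where $k_0$ comes from Lemma 4. Put $\tau=k+1$. We define two families on $S=\mathbb R/\tau\mathbb Z$.

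**The first family.** Let $K_s=H+sG$ for $t\in[0,k]$, and $K_s=0$ for $t\in[k,k+1]$. Its $\tau$-periodic orbits correspond to the fixed points of $\varphi_s^k$. Let $\mathcal X$ consist of the $m$ orbits starting in $O$. Their return maps are hyperbolic and conjugate to one another. So these orbits are nondegenerate and have the same parity.

**The second family.** In cases (a)–(c), let $L_s=H+sG$ on all of $[0,k+1]$. In case (d), let $L_s=H+sG$ on $[0,k]$. On $[k,k+1]$, let it be a fixed Hamiltonian, vanishing near the endpoints, that generates a loop $g$ with $I(g)\ne0$.

Let $\mathcal X'$ be the set of $\tau$-periodic orbits of $L_0$ starting in $O$. Then **no orbit of $\mathcal X'$ has the type of an orbit of $\mathcal X$**:

- In case (a), $\mathcal X'$ is empty, because $m$ does not divide $k+1$.
- In case (b), the two sets consist of the iterates $x^k$ and $x^{k+1}$. The parity of $x^j$ is $(-1)^n\big(\operatorname{sign}\det D\varphi_H|_{E^u}\big)^j$, and its homology class is $j[x]$. One of these distinguishes $j=k$ from $j=k+1$.
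- In case (c), hyperbolicity gives $\mu(x^j)=j\mu(x)$ for the Conley–Zehnder index. So the two indices differ modulo $2N$.
- In case (d), the two indices differ by $2I(g)\neq0$ modulo $2N$.

By Lemma 4(3), both families satisfy the hypotheses of Section 4 with the function $f$.

The two families agree on $[0,k]$. So there is a smooth function $w(t)\ge0$, supported in $[k,k+1]$, with
$$|K_s-L_s|\le w\quad\text{for all }s\in[0,1].$$
We can choose it so that $W=\int w$ **does not depend on $k$ or $f$**.

Let $0<E<\frac13\int_0^1f$, and put $R=\Lambda/T^E\Lambda$. Choose $a<b$ dividing this integral into three equal parts. Apply Proposition 5 to both families, obtaining $K^\pm$ and $L^\pm$. Then
$$K^++w+2\varepsilon\ \ge\ L^+\ \ge\ L^-\ \ge\ K^--w-2\varepsilon .$$

Let $\Psi^K:HF(K^+;R)\to HF(K^-;R)$ and $\Psi^L:HF(L^+;R)\to HF(L^-;R)$ be the continuation maps. By (F1) and (F2), the map $T^{2W+4\varepsilon\tau}\Psi^K$ factors through $\Psi^L$ by type-preserving maps.

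Restrict to the type of an orbit in $\mathcal X$. In this type, Proposition 5 says that $\Psi^L=0$, and that the image of $\Psi^K$ is a nonzero free $R$-module. Hence $T^{2W+4\varepsilon\tau}=0$ in $R$, which means
$$E\le 2W+4\varepsilon\tau .$$
Let $\varepsilon\to0$, and then let $E\to\frac13\int f$. We obtain $\int_0^1f\le6W$.

By Lemma 4(2), $\ell$ is the increasing limit of continuous functions $f$ with $0<f<\ell$. Monotone convergence gives
$$\int_0^1\ell(s)\,ds\le6W<\infty .$$
So $\ell(s)$ is finite for almost every $s$, and Lemma 4(1) completes the proof. ∎

## 6. The generic statements

We use three classical facts [KH]. Transverse homoclinic points persist under $C^1$-small perturbations. They produce a horseshoe for an iterate. By the inclination lemma, a cycle of transverse heteroclinic connections gives a transverse homoclinic point for each periodic point of the cycle.

**Lemma 8.** *Let $O$ be a hyperbolic periodic orbit of $\varphi\in\mathrm{Ham}$ satisfying one of (a)–(d). Arbitrarily $C^\infty$-close to $\varphi$ there is a Hamiltonian diffeomorphism for which $O$ is still a hyperbolic periodic orbit, and each point of $O$ has a transverse homoclinic point.*

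*Proof.* By Theorem 1, there are arbitrarily small $s$ for which $\varphi_s$ has a point $z\in(W^s(O)\cap W^u(O))\setminus O$. The orbit of $z$ accumulates only on $O$. Choose a Darboux ball around $z$ that misses $O$ and the rest of this orbit.

The spaces $T_zW^u$ and $T_zW^s$ are Lagrangian. So there is a linear symplectic map, arbitrarily close to the identity, that makes the first transverse to the second. By cutting off a small quadratic Hamiltonian, realize it as $D\theta(z)$. Here $\theta\in\mathrm{Ham}$ is $C^\infty$-small, fixes $z$, and is supported in the ball.

Put $\psi=\theta\varphi_s$. The orbit of $z$ is unchanged. The stable tangent space at $z$ is determined by the derivatives along the forward orbit, so it is unchanged too. The unstable tangent space becomes $D\theta(T_zW^u)$.

Thus $W^u(x)$ meets $W^s(\psi^jx)$ transversely at $z\notin O$, for some $x\in O$ and some $j$. Applying powers of $\psi$ gives such a connection starting at every point of $O$. These connections form cycles, which proves the lemma. ∎

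**Proof of Theorem 2.** Fix $m\ge2$. If $M$ is simply connected and satisfies (L), allow $m=1$ as well. Consider the set of pairs $(\varphi,x)\in\mathrm{Ham}\times M$ such that $x$ is a hyperbolic periodic point of $\varphi$ of minimal period $m$.

By the implicit function theorem and second countability, this set is covered by countably many graphs of continuous maps $x_i:\mathcal U_i\to M$, with $\mathcal U_i\subset\mathrm{Ham}$ open.

Let $\mathcal U_i'\subset\mathcal U_i$ consist of those $\varphi$ for which $x_i(\varphi)$ has a transverse homoclinic point. This set is open, and it is dense in $\mathcal U_i$ by Lemma 8. So $\mathcal U_i\setminus\mathcal U_i'$ is nowhere dense in $\mathrm{Ham}$. Removing these sets, for all $i$ and $m$, leaves the required residual set. ∎

**Proof of Theorem 3.** We use the following form of the Birkhoff–Lewis–Moser theorem; see [Mo], [Ar, Prop. 8.2] and [CGG, §4.1].

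> If $\varphi\in\mathrm{Ham}$ has a nondegenerate, non-hyperbolic periodic point, then $\varphi$ is a $C^\infty$-limit of Hamiltonian diffeomorphisms with infinitely many hyperbolic periodic points.

Every map in $\mathcal H$ has infinitely many periodic points. This gives one implication.

For the other, suppose that a nonempty open set $\mathcal U$ misses $\mathcal H$. After shrinking $\mathcal U$, each of its elements has only nondegenerate fixed points, and so only finitely many. By Lemma 8, no element of $\mathcal U$ has a hyperbolic periodic point that is not fixed. By the quoted theorem, no element of $\mathcal U$ has a nondegenerate non-hyperbolic periodic point.

Any periodic point can be made nondegenerate by a small local perturbation of its derivative. It follows that every $\varphi\in\mathcal U$ has finitely many periodic points, all fixed and hyperbolic. This proves the equivalence.

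Finally, by Ginzburg–Gürel and Sugimoto [GG1, Su], a generic Hamiltonian diffeomorphism has infinitely many periodic points if $n$ is odd, or $H_{\rm odd}(M;\mathbb Q)\ne0$, or $N\ne1$. By Bai–Shelukhin–Wilkins–Xu [BSWX, §1.2], a map with finitely many periodic points, all hyperbolic, can exist only if $M$ is geometrically uniruled. This means that for every compatible $J$, a nonconstant $J$-holomorphic sphere passes through every point. So in each listed case $\mathcal U$ cannot exist. ∎
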